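\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notations}[equation]{Notations}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\Mb}{\overline{\mathcal M}}
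\newcommand{\Att}{\mathfrak A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\dd}{\mathsf d}
\newcommand{\sol}{\mathsf s}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\ad}{ad}

\title[Coulomb branches and geometric Satake]{Coulomb branches of quivers and the geometric Satake correspondence for Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the geometric Satake correspondence for symmetric Kac--Moody algebras conjectured by Braverman, Finkelberg and Nakajima: the hyperbolic restrictions of the intersection complexes of the Coulomb branches of a quiver are the weight spaces of an irreducible highest weight module. The irreducible components of the attracting sets form a basis of this module and realize its crystal. The Chevalley generators act on them by taking divisors, with nonnegative integer coefficients. Loops are allowed, in which case the Kac--Moody algebra is replaced by a Borcherds algebra.
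\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Kashiwara and Saito showed in~\cite{KS} that the irreducible components of Lusztig's nilpotent varieties form the crystal $\mathcal B(\infty)$ of a symmetric Kac--Moody algebra, and Saito~\cite{Sai} found the crystals $\mathcal B(\lambda)$ in Nakajima's quiver varieties. This picture was extended to quivers with loops by Kang, Kashiwara and Schiffmann~\cite{KKS} and by Bozec~\cite{Boz}. For a reductive group the same crystals have a second realization~\cite{BrG}, by the cycles that Mirkovi\'c and Vilonen used to prove the geometric Satake correspondence~\cite{MV}. That construction takes place in the affine Grassmannian, and does not carry over directly beyond finite type.

Braverman and Finkelberg proposed a substitute in affine type~\cite{BF}. Their proposal is the subject of Nakajima's work on branching~\cite{Nak09}, which is among the reasons given in~\cite{Boz} for studying loops. The general formulation is due to Braverman, Finkelberg and Nakajima. To a quiver, a dominant weight $\lambda$ and a dimension vector $\nu$, they attach an affine Poisson variety $\cM(\nu,\lambda)$ of dimension $2|\nu|$, the \emph{Coulomb branch}. It carries a torus action, hence an attracting set $\Att(\nu,\lambda)$ and a hyperbolic restriction functor. They conjecture in~\cite[Conjecture 3.25]{BFN19} that, for a quiver without loops, the hyperbolic restrictions of the intersection complexes are the top homology groups of the attracting sets, and add up to the irreducible module $V(\lambda)$.

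In finite type this reduces to the usual correspondence, as shown by Krylov~\cite{Kry}. Nakajima proved it in affine type $A$ using bow varieties~\cite{Nak23}. As far as we know, the other types were open, including affine $D$ and $E$. Related results are the realization of $\mathcal B(\infty)$ by based maps to Kashiwara's flag scheme~\cite{BFG} and the categorical action on quantized Coulomb branches~\cite{KWWY}. The assertion on fixed points can also be deduced from Hikita's conjecture, recently proved in~\cite{OAI}.

In this article we prove the conjecture for every finite quiver. We allow loops, and $\mathfrak g$ is then the Borcherds algebra with one simple root for each vertex.

\begin{maintheorem}
Let $\lambda$ be a dominant integral weight of $\mathfrak g$.
\begin{enumerate}
\item The variety $\cM(\nu,\lambda)$ has one fixed point if $\lambda-\nu$ is a weight of $V(\lambda)$, and none otherwise. All irreducible components of $\Att(\nu,\lambda)$ have dimension $|\nu|$, and its intersection with any symplectic leaf is Lagrangian or empty.
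\item The hyperbolic restriction of the intersection complex of $\cM(\nu,\lambda)$ is the space $H^{\mathrm{BM}}_{2|\nu|}(\Att(\nu,\lambda))$, placed in degree $0$.
\item The sum over $\nu$ of these spaces is a $\mathfrak g$-module isomorphic to $V(\lambda)$, in which the summand indexed by $\nu$ has weight $\lambda-\nu$. In the basis of irreducible components, the matrices of $e_i$ and $f_i$ have entries in $\NN$.
\item The set $\bigsqcup_\nu\Irr\Att(\nu,\lambda)$ is a crystal isomorphic to $\mathcal B(\lambda)$.
\end{enumerate}
\end{maintheorem}

We also obtain a Mirkovi\'c--Vilonen basis of the graded dual of $U^+$, with nonnegative structure constants, and a geometric branching rule. We do not treat the sheaf-theoretic forms of tensor product and Levi restriction also discussed in~\cite{BFN19,Nak23}, nor non-symmetric Cartan matrices.

The first section compactifies $\cM(\nu,\lambda)$ as the closure of an explicit family of points in a product of two projective bundles. For $\lambda=0$ this is the zastava space of Mirkovi\'c, Yang and Zhao~\cite{MYZ}, which Dong~\cite{Don} compared with the Coulomb branch. All attracting sets then lie in one ind-projective variety, which replaces the closure of a semi-infinite orbit. In the second section we study its irreducible components one vertex at a time, as in~\cite{KS,Boz}. Vertex operators in the style of~\cite{FK} replace the loop group, and give an analogue of the description of crystal operators in~\cite{BaG}. The operators $e_i$ are hyperplane sections, as they are in finite type~\cite{BKK}. In the third section we define the operators $f_i$ by letting a point collide with the origin, and deduce the Chevalley relations from the reciprocity law for the tame symbol. The last section deals with symplectic leaves and intersection cohomology.

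\section{Compactified Coulomb branches}

We work over $\CC$. Let $Q$ be a finite quiver with vertex set $I$ and $a_{ij}$ arrows from $i$ to $j$. A vertex $i$ is \emph{real} if $a_{ii}=0$, and \emph{imaginary} otherwise. Write $(\alpha_i)$ for the basis of $\ZZ^I$, order $\ZZ^I$ componentwise, and put
\[
(\alpha_i,\alpha_j)=2\delta_{ij}-a_{ij}-a_{ji},\qquad |\nu|=\textstyle\sum_i\nu_i .
\]
Let $\mathfrak g$ be the Borcherds algebra with this Cartan matrix and with generators $e_i,f_i,h_i$. Fix a dominant integral weight $\lambda$, and put $\lambda_i=\lambda(h_i)\in\NN$.

We need two facts about $\mathfrak g$ (see~\cite[9.11, 10.4, 11.13]{Kac} and~\cite{JKK}). The algebra $U^+$ generated by the $e_i$ is defined by the relations
\begin{equation}\label{serre}
(\ad e_i)^{1-(\alpha_i,\alpha_j)}e_j=0\qquad(i\neq j,\text{ with $i$ real or }(\alpha_i,\alpha_j)=0).
\end{equation}
Moreover, with the sum running over the $i$ that are real or satisfy $\lambda_i=0$,
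\begin{equation}\label{dimV}
\dim V(\lambda)_{\lambda-\nu}=\dim\Big(U^+\Big/\sum_i e_i^{\lambda_i+1}U^+\Big)_\nu .
\end{equation}

\subsection{The coordinate ring}

Given $\nu\in\NN^I$, let $S$ be a set with $\nu_i$ elements of colour $i$ for each $i$. For $s,s'\in S$ of colours $i,j$, put $\alpha_s=\alpha_i$, $\lambda_s=\lambda_i$ and $b_{ss'}=a_{ij}-\delta_{ij}$. Let $\fS$ be the group of permutations of $S$ preserving colours. Then $\Aff^\nu=\CC^S/\fS$ is the space of coloured divisors $D=\sum_s\alpha_s\cdot w_s$ of degree $\nu$ on the affine line. We call $D$ \emph{regular} if the $w_s$ are nonzero and pairwise distinct.

The Coulomb branch $\cM(\nu,\lambda)=\Spec\cA$ is the one attached in~\cite{BFN18} to the group $\prod GL_{\nu_i}$ and its representation $\bigoplus_{i\to j}\Hom(\CC^{\nu_i},\CC^{\nu_j})\oplus\bigoplus_i\Hom(\CC^{\lambda_i},\CC^{\nu_i})$. For $\xi\in\ZZ^S$ put
\[
c_\xi=\prod_s w_s^{\lambda_s\max(0,-\xi_s)}\prod_{s\neq s'}(w_{s'}-w_s)^{b_{ss'}\max(0,\xi_s-\xi_{s'})} .
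\]
Until section~\ref{sec4}, we only use the following description of $\cA$. It combines the localization theorem with the filtration by orbits in the affine Grassmannian.

\begin{theorem}[{\cite[\S\S4(vi), 5, 6]{BFN18}}]\label{bfn}
The algebra $\cA$ is a $\CC[\Aff^\nu]$-subalgebra of $\CC(w_s)[u_s^{\pm1}]^{\fS}$. It is a direct sum of $\CC[\Aff^\nu]$-submodules $\cA_\xi$, indexed by the dominant coweights $\xi\in\ZZ^S$, such that:
\begin{enumerate}
\item the exponents of $u$ occurring in $\cA_\xi$ lie in the convex hull of $\fS\xi$;
\item taking the coefficient of $u^\xi$ maps $\cA_\xi$ isomorphically onto $c_\xi\,\CC[w]^{\fS_\xi}$, where $\fS_\xi$ is the stabilizer of $\xi$.
\end{enumerate}
\end{theorem}

The torus $T=(\CC^*)^I$ acts on $\cM(\nu,\lambda)$ by rescaling the $u_s$ of each colour. Fix a cocharacter $\chi$ that is positive on every $\alpha_i$. The \emph{attracting set} $\Att(\nu,\lambda)$ consists of the points $m$ such that $\chi(c)m$ has a limit as $c\to\infty$.

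Let $\cA_{k,l}\subseteq\cA$ consist of the elements whose exponents lie in $[-l,k]^S$. The next lemma is a filtered version of generation by minuscule monopole operators~\cite{BFN18,Wee}.

\begin{lemma}\label{rees}
For $k,l\geq0$, the $\CC[\Aff^\nu]$-modules $\cA_{k,l}$ and $\cA_{k,l+1}/\cA_{k,l}$ are free, and $\cA_{k,l}=(\cA_{1,0})^k(\cA_{0,1})^l$.
\end{lemma}

\begin{proof}
Looking at a maximal component shows that an element of $\cA$ has its exponents in an $\fS$-stable convex set $C$ if and only if it lies in $\bigoplus_{\xi\in C}\cA_\xi$. This gives freeness.

For dominant $\xi\in[-l,k]^S$, write
\[
\xi=\sum_{r=1}^k1_{\{\xi\geq r\}}-\sum_{r=1}^l1_{\{\xi\leq-r\}},
\]
and call the $k+l$ terms $\xi^{(r)}$. They are dominant. None of the linear forms $\xi_s$, $\xi_s-\xi_{s'}$ takes values of opposite signs on two of them, so $c_\xi=\prod c_{\xi^{(r)}}$. A product of elements of the $\cA_{\xi^{(r)}}$ has exponents in the convex hull of $\fS\xi$, and its coefficient of $u^\xi$ is the product of the coefficients of the $u^{\xi^{(r)}}$. The rings $\CC[w]^{\fS_{\xi^{(r)}}}$ generate $\CC[w]^{\fS_\xi}$, as one sees on power sums. So these products span $\cA_\xi$ modulo lower terms, and we conclude by induction on $\xi$.
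\end{proof}

\subsection{Solitons}

\begin{notations}
For $\beta\in\NN^I$, let $\cD_\beta$ be the space of linear forms on $\CC[\Aff^\beta]$ that vanish on an ideal of finite codimension. Put $\cD=\bigoplus\cD_\beta$. The \emph{weights} of $x=\sum x_\beta\in\cD$ are the $\beta$ with $x_\beta\neq0$, and $T$ acts on $\cD$ through this grading. We write $\dd_C$ for evaluation at a divisor $C$, and $1\in\cD_0$ for evaluation at the empty divisor.

The addition map $\Aff^\beta\times\Aff^{\nu-\beta}\to\Aff^\nu$ is finite and flat. Its fibre over $D$ is the closed subscheme of $\Aff^\beta$ formed by the subdivisors of $D$. Let $\cE(D)\subseteq\cD$ be the sum over $\beta$ of the duals of the coordinate rings of these fibres. These spaces form a vector bundle $\cE$ of rank $2^{|\nu|}$ on $\Aff^\nu$, and $\cE(D)\subseteq\cE(D+D')$. A sequence $(D,x)$ converges in $\cE$ if $D$ converges and $\langle x,g\rangle$ converges for every polynomial $g$. The components of $x\in\cE(D)$ of weights $0$ and $\nu$ are multiples of $1$ and $\dd_D$, and we regard $x_0$ and $x_\nu$ as scalars.

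Set
\[
\kappa_{ss'}=(w_{s'}-w_s)^{-b_{ss'}}(w_s-w_{s'})^{-b_{s's}}=\pm(w_s-w_{s'})^{(\alpha_s,\alpha_{s'})},
\]
and extend this bimultiplicatively to a symmetric function $\kappa(C,C')$ of two divisors with disjoint supports. For disjoint $D$ and $D'$, the formula
\[
\langle x\star x',g\rangle=\big\langle x\otimes x',\ \kappa(C,C')\,g(C+C')\big\rangle
\]
defines an isomorphism $\cE(D)\otimes\cE(D')\to\cE(D+D')$, which is regular in $(D,D')$. The product $\star$ is commutative and associative.
\end{notations}

\begin{definition}
For $D=\sum\alpha_s\cdot w_s$ regular and $y\in\CC^S$, the \emph{soliton} $\sol(w,y)\in\cE(D)$ is the $\star$-product of the elements $1+y_s\dd_{\alpha_s\cdot w_s}$. Explicitly,
\[
\sol(w,y)=\sum_{A\subseteq S}y_A\,\kappa_A\,\dd_{D_A},
\]
where $y_A=\prod_{s\in A}y_s$, $\kappa_A=\prod_{\{s,s'\}\subseteq A}\kappa_{ss'}$ and $D_A=\sum_{s\in A}\alpha_s\cdot w_s$.

Let $\sZ(\nu)\subseteq\PP(\cE)$ be the closure of the set of solitons. Let $\Mb(\nu,\lambda)\subseteq\PP(\cE)\times_{\Aff^\nu}\PP(\cE)$ be the closure of the set of triples
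\[
(D,\sigma,\tau)=\big(D,\ \sol(w,y),\ \sol(w,(w_s^{-\lambda_s}y_s)_s)\big).
\]
\end{definition}

Thus $\Mb(\nu,0)\simeq\sZ(\nu)$, and both projections of $\Mb(\nu,\lambda)$ land in $\sZ(\nu)$. The fibre of either variety over a regular divisor is $(\PP^1)^S$, with coordinates $y_s$.

\begin{proposition}\label{comp}
\leavevmode
\begin{enumerate}
\item The Coulomb branch is $T$-equivariantly isomorphic to the open subset $\{\sigma_0\tau_\nu\neq0\}$ of $\Mb(\nu,\lambda)$.
\item The variety $\Mb(\nu,\lambda)$ is flat over $\Aff^\nu$.
\item The subset $\{\tau_\nu=0\}$ consists of the triples $(D+\alpha_i\cdot z,\sigma,\tau)$ with $i\in I$, $z\in\CC$ and $(D,\sigma,\tau)\in\Mb(\nu-\alpha_i,\lambda)$.
\item For disjoint $D$ and $D'$, the map $((\sigma,\tau),(\sigma',\tau'))\mapsto(\sigma\star\sigma',\tau\star\tau')$ identifies the product of the fibres over $D$ and $D'$ with the fibre over $D+D'$.
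\end{enumerate}
\end{proposition}

\begin{proof}
Put $y_s=u_s\prod_{s'\neq s}(w_{s'}-w_s)^{b_{ss'}}$. For $A\subseteq S$ we have
\[
c_{1_A}u^{1_A}=y_A\kappa_A,\qquad
c_{1_A-1_S}u^{1_A-1_S}=\frac{y_A\kappa_A\prod_{s\in A}w_s^{-\lambda_s}}{y_S\kappa_S\prod_{s\in S}w_s^{-\lambda_s}} .
\]
By~\ref{bfn}, $\cA_{1,0}$ is therefore the module of linear forms on $\cE$ evaluated at $\sigma/\sigma_0$, and $\cA_{0,1}$ is the same module evaluated at $\tau/\tau_\nu$. By~\ref{rees}, the bihomogeneous coordinate ring of $\Mb(\nu,\lambda)$ is $\bigoplus_{k,l\geq 0}\cA_{k,l}$. The coordinates $\sigma_0$ and $\tau_\nu$ are the elements $1$ of $\cA_{1,0}$ and $\cA_{0,1}$. This proves (1) and (2).

Lemma~\ref{rees} also shows that $\{\tau_\nu=0\}$ is flat over $\Aff^\nu$. Hence it is the closure of its part over regular divisors, which is the locus where some $y_s$ vanishes. The map $\Mb(\nu-\alpha_i,\lambda)\times\CC\to\PP(\cE)\times_{\Aff^\nu}\PP(\cE)$ in (3) is proper, and its image is the closure of the locus where some $y_s$ of colour $i$ vanishes. This proves (3).

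For (4), addition of disjoint divisors is \'etale, and closures commute with \'etale base change. After this base change, $\star$ is a Segre embedding that identifies pairs of solitons with solitons.
\end{proof}

\begin{remark}\label{top}
Applying (3) repeatedly, we see that any point $x$ of $\sZ(\nu)$ has a greatest weight $\tp(x)$, and that its component of this weight is a nonzero multiple of some $\dd_C$. In the same way, if $(D,\sigma,\tau)\in\Mb(\nu,\lambda)$, then $(C,\sigma,\tau)\in\Mb(\tp(\tau),\lambda)$ for a subdivisor $C$ of $D$.
\end{remark}

Replacing each subdivisor $C$ by $D-C$ defines a linear involution $x\mapsto x^*$ of $\cE$. It preserves $\sZ(\nu)$, because $\sol(w,y)^*$ is proportional to $\sol(w,y')$ with $y'_s=(y_s\prod_{s'\neq s}\kappa_{ss'})^{-1}$. The map $(\sigma,\tau)\mapsto(\tau^*,\sigma^*)$ is then an involution of $\cM(\nu,\lambda)$ inverting the action of $T$, so the sign of $\chi$ is immaterial.

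\subsection{Central fibres and attracting sets}

\begin{notations}
Let $\cD^0\subseteq\cD$ consist of the linear forms supported at the origin. Let $\sF(\nu)\subseteq\PP(\cD^0)$ be the reduced fibre of $\sZ(\nu)$ over $\nu\cdot0$, and put $\sF=\bigcup_\nu\sF(\nu)$. Let $\sF^\lambda\subseteq\sF$ be the set of $x$ such that $(\nu\cdot0,1,x)\in\Mb(\nu,\lambda)$ for some $\nu$. We write $t^\gamma$ for the pushforward along $C\mapsto C+\gamma\cdot0$, and also for $t^\gamma1=\dd_{\gamma\cdot0}$.
\end{notations}

\begin{lemma}\label{central}
The variety $\sF(\nu)$ is projective, $T$-stable and of pure dimension $|\nu|$. It equals $\{x\in\sF\mid\tp(x)\leq\nu\}$, and
\[
\sF(\nu)\cap\{x_\nu=0\}=\bigcup_i\sF(\nu-\alpha_i),\qquad
\sF(\nu)\cap\{x_0=0\}=\bigcup_it^{\alpha_i}\sF(\nu-\alpha_i).
\]
In particular $x_0x_\nu\neq0$ on a dense subset of $\sF(\nu)$. Each $x\in\sF(\nu)$ has a least weight $\gamma$, and lies in $t^\gamma\sF(\nu-\gamma)$.
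\end{lemma}

\begin{proof}
The dimension comes from~\ref{comp}(2). The first equality and the description by $\tp(x)$ come from~\ref{comp}(3). The involution $*$ turns the first equality into the second, and the last assertion follows by iteration.
\end{proof}

\begin{proposition}\label{attr}
The set $\sF^\lambda\cap\sF(\nu)$ is closed, and $(D,\sigma,\tau)\mapsto\tau$ identifies $\Att(\nu,\lambda)$ with $\{x\in\sF^\lambda\mid\tp(x)=\nu\}$. The only possible fixed point of $\chi$ in $\cM(\nu,\lambda)$ is $(\nu\cdot0,1,t^\nu)$. For $x\in\sF^\lambda$ and $i\in I$, we have $\langle x_{\alpha_i},w^{\lambda_i}\rangle=0$.
\end{proposition}

\begin{proof}
By~\ref{comp}(3) and~\ref{top}, $\sF^\lambda\cap\sF(\nu)$ is the set of $x$ with $(\nu\cdot0,1,x)\in\Mb(\nu,\lambda)$, which is closed.

The coordinates of $\sigma_\beta/\sigma_0$ have weight $\beta$, and those of $\tau_\beta/\tau_\nu$ have weight $\beta-\nu$. So a point of $\cM(\nu,\lambda)$ is attracted if and only if $\sigma=1$. For such a point, let $D'$ be the part of $D$ away from the origin, and let $(\sigma',\tau')$ be the corresponding factor in~\ref{comp}(4). Then $\sigma'=1$. Away from the origin, $\tau'$ is obtained from $\sigma'$ by multiplying by the invertible function $\prod w_s^{-\lambda_s}$ of the subdivisor, so $\tau'=1$. As $\tau_\nu\neq0$, the divisor $D'$ is empty. This gives the description of $\Att(\nu,\lambda)$ and of the fixed points.

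The last assertion follows from the identity $\sigma_0\langle\tau_{\alpha_i},w^{\lambda_i}\rangle=\tau_0\langle\sigma_{\alpha_i},1\rangle$, which holds on a dense subset of $\Mb(\nu,\lambda)$.
\end{proof}

The next proof adapts the hyperplane argument of~\cite{MV}.

\begin{proposition}\label{pure}
Every irreducible component of $\Att(\nu,\lambda)$ has dimension $|\nu|$. Taking closures therefore identifies $\Irr\Att(\nu,\lambda)$ with the set of $Z\in\Irr\sF(\nu)$ contained in $\sF^\lambda$.
\end{proposition}

\begin{proof}
The upper bound follows from~\ref{central} and~\ref{attr}. Given $m\in\Att(\nu,\lambda)$, we construct irreducible closed subsets $Y_0=\cM(\nu,\lambda)\supset Y_1\supset\cdots$ containing $m$. Let $\beta$ be the generic value of $\tp(\sigma)$ on $Y_k$. If $\beta=0$, then $Y_k\subseteq\Att(\nu,\lambda)$ and we stop. Otherwise, by~\ref{top}, the regular function $\phi=\langle\sigma_\beta,1\rangle/\sigma_0$ vanishes exactly at the points of $Y_k$ where $\tp(\sigma)<\beta$. Let $Y_{k+1}$ be a component of this zero set through $m$. At each step the dimension drops by one and $|\beta|$ drops by at least one. So we stop after at most $|\nu|$ steps, in dimension at least $|\nu|$.
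\end{proof}

\section{Irreducible components}

\begin{definition}
For $i\in I$ and $0\leq l\leq\nu_i$, set
\[
\sF(\nu)_{i,l}=\{x\in\sF(\nu)\mid x_{\nu-l\alpha_i}\neq0,\text{ and }x_{\nu-k\alpha_i}=0\text{ for }k>l\}.
\]
\end{definition}

These sets are locally closed, and $\sF(\nu)_{i,l}\cap\sF(\nu-l\alpha_i)=\sF(\nu-l\alpha_i)_{i,0}$. The next two subsections prove the following.

\begin{theorem}\label{product}
Put $\gamma=\nu-l\alpha_i$. There is an isomorphism $\CC^l\times\sF(\gamma)_{i,0}\to\sF(\nu)_{i,l}$ whose restriction to $\{0\}\times\sF(\gamma)_{i,0}$ is the inclusion.
\end{theorem}

\subsection{The case of a real vertex}

Let $i$ be real, and abbreviate $\dd_{\alpha_i\cdot z}$ to $\dd_z$. For $x\in\cD^0$ and a polynomial $g$, consider
\[
G_k(z_1,\dots,z_k)=\langle\dd_{z_1}\star\dots\star\dd_{z_k}\star x,\ g\rangle .
\]
Two points of colour $i$ contribute the factor $-(z_r-z_{r'})^2$, and $x$ only sees finitely many Taylor coefficients at the origin. Hence $G_k$ is a symmetric Laurent polynomial that vanishes on the diagonals. Its pole order in each variable has a bound depending only on $x$.

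For $\varphi\in\CC[z^{\pm1}]$, define an operator on $\cD^0$ by
\[
\langle E(\varphi)x,g\rangle=\Res_{z=0}\varphi(z)\,G_1(z)\,dz .
\]
Then $\langle E(\varphi_1)\cdots E(\varphi_k)x,g\rangle$ is the residue of $\varphi_1(z_1)\cdots\varphi_k(z_k)G_k$ in all variables. So these operators commute. The definition also gives, with a sign depending only on $i$ and $\gamma$,
\begin{equation}\label{shift}
E(\varphi)\,t^\gamma=t^\gamma E\big(\pm z^{(\alpha_i,\gamma)}\varphi\big).
\end{equation}

\begin{proposition}\label{flow}
The operator $E(\varphi)$ is locally nilpotent, and $\exp E(\varphi)$ preserves $\sF$.
\end{proposition}

\begin{proof}
Fix $x\in\cD^0$ and a large integer $r$. For $\varepsilon\neq0$, let $x(\varepsilon)$ be the $\star$-product of $x$ and of the $r$ elements $1+\frac1rz\varphi(z)\dd_z$ with $z^r=\varepsilon$. Since $G_k$ vanishes on the diagonals,
\[
\langle x(\varepsilon),g\rangle=\sum_{k\geq0}\frac1{k!\,r^k}\sum_{z_1^r=\dots=z_k^r=\varepsilon}z_1\varphi(z_1)\cdots z_k\varphi(z_k)\,G_k(z_1,\dots,z_k),
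\]
and the terms with $k>r$ are zero. For $n>-r$, the average $\frac1r\sum_{z^r=\varepsilon}z^n$ tends to $\delta_{n,0}$ as $\varepsilon\to0$. By the bound on poles, we can choose $r$ independently of $k$ and $g$ so that only such exponents occur. The $k$-th term then tends to $\langle E(\varphi)^kx,g\rangle/k!$. Thus $E(\varphi)^{r+1}x=0$ and $x(\varepsilon)\to\exp E(\varphi)\,x$.

If $x\in\sF(\nu)$, then $x(\varepsilon)\in\sZ(\nu+r\alpha_i)$ by~\ref{comp}(4). The limit is nonzero, so it lies in $\sF(\nu+r\alpha_i)$.
\end{proof}

\begin{lemma}\label{rankone}
The open subset $\{x_0=1\}$ of $\sF(l\alpha_i)$ consists of the points $\exp E(\varphi)\,1$ with $\varphi$ in the span of $z^{-1},\dots,z^{-l}$.
\end{lemma}

\begin{proof}
A soliton of colour $i$ satisfies
\[
\langle x_{k\alpha_i},g\rangle=\frac1{k!}\Big\langle x_{\alpha_i}^{\otimes k},\ g\prod_{r<r'}\big(-(z_r-z_{r'})^2\big)\Big\rangle,
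\]
and this persists on $\sZ(l\alpha_i)\cap\{x_0=1\}$. On the central fibre, $x_{\alpha_i}$ is a linear form on $\CC[z]/z^l$. So it is $g\mapsto\Res\varphi g\,dz$ for a unique $\varphi$ as stated, and $x=\exp E(\varphi)\,1$. Our open subset is therefore closed in an affine space of dimension $l$. It has dimension $l$ by~\ref{central}.
\end{proof}

\begin{proof}[Proof of~\ref{product} for $i$ real]
Let $L\simeq\CC^l$ be spanned by the $z^{-(\alpha_i,\gamma)-k}$ with $1\leq k\leq l$. Let $p$ be the projection of $\cD^0$ to the weights in $\gamma+\ZZ\alpha_i$. It commutes with every $E(\varphi)$. If $x\in\sF(\nu)$ and $p(x)\neq0$, then $x'=\exp E(\varphi)\,x$ lies in $\sF$ and has all its weights below elements of $\gamma+\ZZ\alpha_i$. Hence $\tp(x')$ is the greatest weight of $p(x')$.

Take $x\in\sF(\gamma)_{i,0}$ and $\varphi\in L$. Up to a scalar $p(x)=t^\gamma$. By~\eqref{shift} and~\ref{rankone}, $p(x')$ has least weight $\gamma$ and greatest weight at most $\nu$. So $x'\in\sF(\nu)_{i,l}$, and this defines our morphism $(\varphi,x)\mapsto x'$.

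Conversely, take $x'\in\sF(\nu)_{i,l}$. The point $p(x')$ is a limit of $x'$ under a cocharacter of $T$, so it lies in $\sF(\nu)$. Its least weight is $\gamma$, so it lies in $t^\gamma\sF(l\alpha_i)$. By~\ref{rankone} it equals $\exp E(\varphi)\,t^\gamma$ for a unique $\varphi\in L$, which depends linearly on $x'_{\gamma+\alpha_i}$ once $x'_\gamma$ is normalized to $t^\gamma$. Then $x=\exp E(-\varphi)\,x'$ satisfies $p(x)=t^\gamma$, hence $x\in\sF(\gamma)_{i,0}$. This is the inverse morphism.
\end{proof}

\subsection{The case of a vertex with loops}

\begin{lemma}\label{loops}
If $i$ is imaginary, $\sF(n\alpha_i)$ is the projective space spanned by $1,t^{\alpha_i},\dots,t^{n\alpha_i}$.
\end{lemma}

\begin{proof}
Both sides have dimension $n$, so one inclusion suffices. A point of $\sF(n\alpha_i)$ is the limit of a soliton with coordinates $w_s,y_s\in\CC(\!(\varepsilon)\!)^*$, where the $w_s$ have positive valuation.

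If $a_{ii}=1$, then $\kappa=1$ and $\star$ is convolution, which is defined and continuous everywhere. The limit is then a product of $n$ nonzero linear combinations of $1$ and $t^{\alpha_i}$.

If $a_{ii}\geq2$, every $\kappa_{ss'}$ has negative valuation. So the valuation $v(A)$ of $y_A\kappa_A$ satisfies $v(A\cup B)+v(A\cap B)<v(A)+v(B)$ whenever neither of $A$, $B$ contains the other. The subsets minimizing $v$ thus form a chain. Their cardinalities are distinct, so the leading terms of the soliton do not cancel, and the limit is a combination of the $t^{k\alpha_i}$.
\end{proof}

\begin{proof}[Proof of~\ref{product} for $i$ imaginary]
Put $n=\nu_i$ and $\nu'=\nu-n\alpha_i$. Let $Y_n$ be the part of $\sZ(\nu)$ over the divisors $n\alpha_i\cdot0+D'$ with $D'\in\Aff^{\nu'}$. Define $Y_{n-l}\subseteq\sZ(\gamma)$ in the same way. By flatness, each is the closure of its part over regular $D'$.

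The function $C\mapsto\kappa(\alpha_i\cdot0,D'-C)^{-1}$ is regular on the subdivisors of $D'$, because $D'$ has no point of colour $i$. Multiplication by it is an endomorphism $\rho$ of the bundle $\cE$ on $\Aff^{\nu'}$, equal to the identity in weight $\nu'$. By~\ref{comp}(4) and~\ref{loops}, the points of $Y_n$ over a regular $D'$ are the sums $\sum_{k=0}^nc_k\,t^{k\alpha_i}\rho^kx'$ with $c\in\PP^n$ and $(D',x')\in\sZ(\nu')$.

Every point of $Y_n$ can therefore be written $x=\sum_kt^{k\alpha_i}x^{(k)}$ with $x^{(k)}\in\cE(D')$. The following statements hold for regular $D'$, hence for all $D'$:
\begin{enumerate}
\item[(a)] for $x\in Y_n$, the vectors $x^{(k+r)}$ and $\rho^rx^{(k)}$ are linearly dependent;
\item[(b)] for $x\in Y_n$, the truncation $\sum_{k\leq n-l}t^{k\alpha_i}x^{(k)}$ lies in $Y_{n-l}$ if it is nonzero;
\item[(c)] for $x\in Y_{n-l}$ and $c\in\CC^l$, the point $x+\sum_{r=1}^lc_r\,t^{(n-l+r)\alpha_i}\rho^rx^{(n-l)}$ lies in $Y_n$.
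\end{enumerate}
Over $D'=\nu'\cdot0$, statement (c) defines a morphism $\CC^l\times\sF(\gamma)_{i,0}\to\sF(\nu)_{i,l}$. On $\sF(\nu)_{i,l}$, the component of weight $\nu'$ of $\rho^rx^{(n-l)}$ is nonzero. So (a) recovers the $c_r$ as regular functions, and (b) recovers the point of $\sF(\gamma)_{i,0}$.
\end{proof}

\subsection{Hyperplane sections}

\begin{notations}
Let $\cH_\nu$ be the $\CC$-vector space with basis $\Irr\sF(\nu)$. Put $\cH=\bigoplus\cH_\nu$, so that $\cH_0=\CC$. Let $\cH(\lambda)$ be spanned by the components contained in $\sF^\lambda$. By~\ref{pure},
\[
\cH(\lambda)_\nu=H^{\mathrm{BM}}_{2|\nu|}(\Att(\nu,\lambda)).
\]
For $Z\in\Irr\sF(\nu)$, let $\epsilon_i(Z)$ be the integer $l$ such that $Z\cap\sF(\nu)_{i,l}$ is dense in $Z$. By~\ref{product} this intersection is $\CC^l\times Y$, with $Y$ irreducible. Writing $\tilde e_i^{\max}Z$ for the closure of $Y$, we get a bijection
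\begin{equation}\label{bij}
\tilde e_i^{\max}:\{Z\in\Irr\sF(\nu)\mid\epsilon_i(Z)=l\}\to\{Z'\in\Irr\sF(\nu-l\alpha_i)\mid\epsilon_i(Z')=0\}.
\end{equation}
\end{notations}

\begin{definition}
By~\ref{central}, the divisor of the linear coordinate $x_\nu$ on $Z\in\Irr\sF(\nu)$ can be written uniquely as
\[
\dv(x_\nu|_Z)=\sum_ie_i[Z],\qquad e_i[Z]\in\cH_{\nu-\alpha_i}.
\]
Put $e_i^*=*\,e_i\,*$, so that $\dv(x_0|_Z)=\sum_it^{\alpha_i}e_i^*[Z]$.
\end{definition}

The matrices of the $e_i$ have entries in $\NN$, and the $e_i$ preserve $\cH(\lambda)$. The divisors of $x_0$ and $x_\nu$ on $Z$ have no common component. So intersecting with them in either order gives the same cycle~\cite[Theorem 2.4]{Ful}. Sorting its components by their least and greatest weights, we get
\begin{equation}\label{commute}
e_ie_j^*=e_j^*e_i .
\end{equation}

\begin{proposition}\label{perfect}
Let $Z\in\Irr\sF(\nu)$ and $l=\epsilon_i(Z)$. Then $e_i^{l+1}[Z]=0$, and $e_i^l[Z]$ is a positive multiple of $[\tilde e_i^{\max}Z]$. The kernel of $e_i^k$ is spanned by the components with $\epsilon_i<k$, and
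\[
\bigcap_i\ker e_i=\bigcap_i\ker e_i^*=\cH_0 .
\]
\end{proposition}

\begin{proof}
We claim that the support of $e_i^k[Z]$ is the closure of $\{x\in Z\mid\tp(x)=\nu-k\alpha_i\}$. One inclusion follows from~\ref{central}. For the other, let $k>0$ and let $x$ be such a point. It lies on a component of some $e_j[Z]$. Then $\nu-k\alpha_i\leq\nu-\alpha_j$, so $j=i$. There are no cancellations, so the claim follows by induction.

The set in the claim is empty for $k>l$, and it is $\{0\}\times Y$ for $k=l$. This proves the first assertion. Since~\eqref{bij} is injective, a nonzero vector is not killed by $e_i^l$ when $l$ is the largest value of $\epsilon_i$ on its support. This gives the description of $\ker e_i^k$.

If $\nu\neq0$, then $Z$ is projective of positive dimension and meets $\{x_\nu=0\}$. So $\epsilon_i(Z)>0$ for some $i$. The last assertion follows, using $*$ for the $e_i^*$.
\end{proof}

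\section{Highest weight modules}

\subsection{Collisions}

We use the following reciprocity law. Let $\eta$ and $\theta$ be nonzero rational functions on an irreducible variety $X$. Suppose that at the generic point of each prime divisor $W$, either one of them is a unit or $X$ is regular. Then
\begin{equation}\label{recip}
\sum_W\dv\Big(\big(\eta^{\ord_W\theta}\,\theta^{-\ord_W\eta}\big)\big|_W\Big)=0
\end{equation}
as a cycle on $X$. This says that the tame symbol followed by the divisor map is zero in the Gersten complex~\cite[\S8.1]{GS}.

\begin{notations}
Take $Z\in\Irr\sF(\nu)$ and $Z'\in\Irr\sF(\nu')$. In this subsection we work in the chart $x_0=1$, which meets every component, and use the same letters for the corresponding open subsets. Let $x'_z$ be the translate of $x'\in Z'$ to the point $z$ of the affine line. Let $\cX(Z,Z')$ be the closure of
\[
\{(z,\ x\star x'_z)\mid z\in\CC^*,\ x\in Z,\ x'\in Z'\}\simeq\CC^*\times Z\times Z'
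\]
in the pullback of $\cE$ along $z\mapsto\nu\cdot0+\nu'\cdot z$. By~\ref{comp}(4), its fibre at $z=0$ lies in $\sF(\nu+\nu')$. The prime divisors in this fibre, which we call \emph{vertical}, have dimension $|\nu+\nu'|$. They are therefore components of $\sF(\nu+\nu')$.
\end{notations}

\begin{definition}
Let $[Z]\cdot[Z']\in\cH_{\nu+\nu'}$ be the divisor of $z$ on $\cX(Z,Z')$. When $Z'=\sF(\alpha_i)$, write $x'=1+y\,t^{\alpha_i}$, and let $f_i[Z]\in\cH_{\nu+\alpha_i}$ be the vertical part of the divisor of the rational function $\eta=z^{\lambda_i}y$. Thus
\[
\dv(\eta)=[\CC\times Z]+f_i[Z].
\]
\end{definition}

\begin{proposition}\label{chevalley}
The $e_j$ are derivations of this product. On $\cH_\nu$ we have
\[
e_jf_i-f_ie_j=\delta_{ij}\big(\lambda_i-(\alpha_i,\nu)\big).
\]
\end{proposition}

\begin{proof}
Put $\partial=\sum_je_j$. Let $\theta$ be the coordinate of weight $\nu+\nu'$ on $\cX(Z,Z')$. It is regular, and it is a unit at the generic point of each vertical divisor by~\ref{central}. For $z\neq0$ it equals $\pm z^{(\nu,\nu')}x_\nu x'_{\nu'}$. Extending $\cX$ bilinearly, we get
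\[
\dv(\theta)=\cX(\partial[Z],Z')+\cX(Z,\partial[Z']).
\]
For the pair $(z,\theta)$, the identity~\eqref{recip} reads $\partial[Z]\cdot[Z']+[Z]\cdot\partial[Z']-\partial([Z]\cdot[Z'])=0$.

Now take $Z'=\sF(\alpha_i)$ and the pair $(\eta,\theta)$. Three kinds of divisors contribute to~\eqref{recip}.
\begin{itemize}
\item[$\triangleright$] The vertical ones, along which $\theta$ is a unit, contribute $-\partial f_i[Z]$.
\item[$\triangleright$] The components of $\cX(\partial[Z],Z')$, along which $\eta$ is a unit, contribute $\CC\times\partial[Z]+f_i\partial[Z]$.
\item[$\triangleright$] At the generic point of $\CC\times Z$, the variety is regular and both functions have order one. There $\eta/\theta=\pm z^{\lambda_i-(\alpha_i,\nu)}/x_\nu$, which contributes $(\lambda_i-(\alpha_i,\nu))[Z]-\CC\times\partial[Z]$.
\end{itemize}
Hence $(\partial f_i-f_i\partial)[Z]=(\lambda_i-(\alpha_i,\nu))[Z]$. Both assertions follow by separating degrees.
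\end{proof}

\begin{proposition}\label{stable}
If $Z\subseteq\sF^\lambda$, then $f_i[Z]$ is an effective cycle supported in $\sF^\lambda$.
\end{proposition}

\begin{proof}
Let $(z,\tau)$ denote a point of $\cX(Z,\sF(\alpha_i))$. For $z\neq0$, the last assertion of~\ref{attr} gives
\[
\langle\tau_{\alpha_i},w^{\lambda_i}\rangle=\langle x_{\alpha_i},w^{\lambda_i}\rangle+z^{\lambda_i}y=\eta .
\]
So $\eta$ is regular and its divisor is effective. For $z\neq0$, \ref{comp}(4) shows that
\[
(\nu\cdot0+\alpha_i\cdot z,\ 1+\eta\,\dd_{\alpha_i\cdot z},\ \tau)\in\Mb(\nu+\alpha_i,\lambda).
\]
By continuity this holds at $z=0$ too. Where $z=\eta=0$, it says that $\tau\in\sF^\lambda$.
\end{proof}

\begin{example}
Take two vertices joined by $m\geq1$ arrows, and $\nu=\alpha_1+\alpha_2$. Then $\sZ(\nu)$ is the family of quadrics $x_{\alpha_1}x_{\alpha_2}=\pm(w_1-w_2)^mx_0x_\nu$. Its central fibre is the union of the planes $P_1=\{x_{\alpha_2}=0\}$ and $P_2=\{x_{\alpha_1}=0\}$, and $f_2[\sF(\alpha_1)]=(\lambda_2+m)[P_1]+\lambda_2[P_2]$.
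\end{example}

\subsection{The Serre relations}

\begin{proposition}\label{serreprop}
The operators $e_i$ on $\cH$ satisfy~\eqref{serre}.
\end{proposition}

\begin{proof}
Put $m=-(\alpha_i,\alpha_j)$, $\Theta=(\ad e_i)^{m+1}e_j$ and $\nu=\alpha_j+(m+1)\alpha_i$. We first show that $\Theta$ kills $\cH_\nu$. If $m=0$, loops play no role in degrees at most $\nu$, so we may assume in all cases that $i$ is real.

Suppose that some $x\in\sF(\nu)_{i,0}$ has $x_0=1$. The only weight of $x$ involving $\alpha_j$ is $\nu$. Since $(\alpha_i,\nu)=m+2$, formula~\eqref{shift} gives $E(z^{-m-2})t^\nu=0$. So $\nu$ is also the only weight of $x'=\exp E(z^{-m-2})\,x$ involving $\alpha_j$. By~\ref{flow}, $x'\in\sF$. Its greatest weight must be $\nu$, so $x'\in\sF(\nu)$. Then $x_{\alpha_i}$ and $x'_{\alpha_i}$ both vanish on $w^{m+1}$. But their difference $E(z^{-m-2})1$ takes the value $1$ on $w^{m+1}$, a contradiction.

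Thus $\epsilon_i>0$ on $\Irr\sF(\nu)$, and $e_i:\cH_\nu\to\cH_{\nu-\alpha_i}$ is injective by~\ref{perfect}. Let $\mu_i$ be right multiplication by $[\sF(\alpha_i)]$. By~\ref{chevalley} we have $[e_k,\mu_i]=\delta_{ki}$. Hence $\mu_i$ commutes with $\Theta$, and it is injective because $e_i$ is locally nilpotent. Comparing dimensions gives $\cH_\nu=\mu_i\cH_{\nu-\alpha_i}$. As $\Theta$ kills $\cH_{\nu-\alpha_i}$ for degree reasons, it kills $\cH_\nu$.

Now let $v\in\cH_{\nu'}$ with $\nu'\neq\nu$. By~\eqref{commute} and induction on $|\nu'|$, we have $e_k^*\Theta v=\Theta e_k^*v=0$ for all $k$. So $\Theta v=0$ by~\ref{perfect}.
\end{proof}

\subsection{The modules $V(\lambda)$}

\begin{theorem}\label{satake}
Let the Cartan subalgebra act on $\cH(\lambda)_\nu$ by the weight $\lambda-\nu$. The operators $e_i$ and $f_i$ then make $\cH(\lambda)$ a $\mathfrak g$-module isomorphic to $V(\lambda)$. In particular, $\cM(\nu,\lambda)$ has a fixed point if and only if $V(\lambda)_{\lambda-\nu}\neq0$.
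\end{theorem}

\begin{proof}
By~\ref{serreprop} there is a linear map
\begin{equation}\label{character}
\cH_\nu\to(U^+_\nu)^*,\qquad v\mapsto(a\mapsto av\in\cH_0).
\end{equation}
It is injective by~\ref{perfect}.

Suppose that $i$ is real or $\lambda_i=0$. The variety $\sF((\lambda_i+1)\alpha_i)$ is irreducible, and $\langle x_{\alpha_i},w^{\lambda_i}\rangle$ does not vanish identically on it. This follows from~\ref{rankone} in the first case and from $\sF(\alpha_i)=\PP^1$ in the second. By~\ref{attr}, $\cH(\lambda)_{(\lambda_i+1)\alpha_i}=0$. As $\cH(\lambda)$ is stable under $U^+$, its image by~\eqref{character} vanishes on $e_i^{\lambda_i+1}U^+$. So~\eqref{dimV} gives
\[
\dim\cH(\lambda)_\nu\leq\dim V(\lambda)_{\lambda-\nu}.
\]

By~\ref{chevalley} and~\ref{stable}, $\cH(\lambda)$ is a module over the Lie algebra $\tilde{\mathfrak g}$ defined by the Chevalley relations alone. The submodule generated by $\cH_0$ has highest weight $\lambda$. It therefore surjects onto the simple $\tilde{\mathfrak g}$-module of highest weight $\lambda$, which is $V(\lambda)$. By the inequality above, this submodule is all of $\cH(\lambda)$ and the surjection is an isomorphism. The last assertion follows from~\ref{attr} and~\ref{pure}.
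\end{proof}

\begin{corollary}\label{basis}
The map~\eqref{character} is an isomorphism of algebras from $\cH$ to the graded dual of $U^+$. The irreducible components form a basis of this algebra with structure constants in $\NN$, and each subspace $\cH(\lambda)\simeq V(\lambda)$ is spanned by part of this basis.
\end{corollary}

\begin{proof}
The map is multiplicative because the $e_i$ are derivations. If $\lambda_i\geq\nu_i$ for all $i$, then $\dim\cH(\lambda)_\nu=\dim U^+_\nu$ by~\ref{satake} and~\eqref{dimV}. So it is surjective.
\end{proof}

\subsection{Crystals and branching}

Suppose that $l=\epsilon_i(Z)>0$. By~\ref{perfect} and~\eqref{bij}, exactly one component $\tilde e_iZ$ of $e_i[Z]$ has $\epsilon_i=l-1$. The others are killed by $e_i^{l-1}$, and $\tilde e_iZ$ determines $Z$. This means that the components form a \emph{perfect basis} of $\cH(\lambda)$. The coloured graph of any perfect basis of $V(\lambda)$ is the crystal graph of $\mathcal B(\lambda)$. This was proved by Berenstein and Kazhdan~\cite{BK} for Kac--Moody algebras, and by Kang, Oh and Park~\cite{KOP} for Borcherds algebras. We obtain:

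\begin{theorem}\label{crystal}
The maps $\tilde e_i$ make $\bigsqcup_\nu\Irr\Att(\nu,\lambda)$ a crystal isomorphic to $\mathcal B(\lambda)$.
\end{theorem}

For $J\subseteq I$, let $\chi_J$ be a cocharacter of $T$ that vanishes on $\alpha_j$ for $j\in J$ and is positive on the other simple roots.

\begin{corollary}
The space of vectors of $V(\lambda)_{\lambda-\nu}$ killed by all $e_j$, $j\in J$, has as a basis the components of $\Att(\nu,\lambda)$ that $\chi_J$ contracts to the fixed point.
\end{corollary}

\begin{proof}
By~\ref{perfect}, this space is spanned by the $Z$ with $\epsilon_j(Z)=0$ for all $j\in J$. The limit of $x\in\Att(\nu,\lambda)$ under $\chi_J$ is its projection to the weights in $\nu-\NN^J$. So a contracted component has $\epsilon_j=0$ for $j\in J$.

If $Z$ is not contracted, one of these limits has least weight $\gamma\neq\nu$, and a further limit gives $t^\gamma\in Z$. This point lies on a component of some $e_j[Z]$. Then $\gamma\leq\nu-\alpha_j$, so $j\in J$ and $\epsilon_j(Z)>0$.
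\end{proof}

\begin{remark}
A vertex with loops contributes one simple root here, as in~\cite{KKS}. The algebra of~\cite{Boz} has instead a generator for each pair $(i,l)$, with $l\geq1$ arbitrary when $i$ is imaginary, and the form $((i,l),(j,k))=lk(\alpha_i,\alpha_j)$. On any finite set of pairs this is the form of a quiver with loops. Our results therefore also apply to the Borcherds algebra defined by this form.
\end{remark}

\section{Symplectic leaves and intersection cohomology}\label{sec4}

Write $\cM=\cM(\nu,\lambda)$, $\Att=\Att(\nu,\lambda)$ and $n=|\nu|$, and let $\mathfrak R$ be the attracting set of $\chi^{-1}$. The Poisson bracket of $\cA$ is $T$-invariant. It is induced by the standard bracket for which $w_s$ and $\log u_s$ are conjugate coordinates~\cite{BFN18}.

Bellamy proved that $\cM$ has symplectic singularities~\cite{Bel}. By~\cite[Theorem 2.3]{Kal}, it then has finitely many symplectic leaves, the open one is the smooth locus, and the normalization of the closure of each leaf has symplectic, hence rational, singularities.

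\subsection{The Lagrangian property}

\begin{proposition}\label{lagr}
The intersection of $\Att$ with a symplectic leaf $\Sigma$ is Lagrangian or empty. The same holds for $\mathfrak R$.
\end{proposition}

\begin{proof}
The leaves are the components of the iterated singular loci, minus their own singular points, so they are permuted by the involution exchanging $\Att$ and $\mathfrak R$. It is thus enough to treat $\Att$.

Choose a projective $T$-equivariant resolution $\tilde\Sigma$ of the closure of $\Sigma$ that is an isomorphism over $\Sigma$. The symplectic form extends to an invariant form $\omega$ on $\tilde\Sigma$, and $H^2(\tilde\Sigma,\mathcal O)=0$. A component $P$ of the fixed locus of $\chi$ lies over the fixed point of $\cM$, so it is smooth and projective. The class of $\bar\omega$ in $H^2(P,\mathcal O)$ is zero, hence $\omega|_P=0$. By invariance, the restriction of $\omega$ to the attracting cell of $P$ is the pullback of $\omega|_P$, so it vanishes too. These cells cover $\Att\cap\Sigma$, which is therefore isotropic.

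It remains to bound the dimension from below. The elements of $\cA$ that are polynomial in $u$ form a Poisson subalgebra $\cA^+$. By~\ref{rees} it is the coordinate ring of the chart $\{\sigma_0=1\}$ of $\sZ(\nu)$. In this chart, the subset $\{\tp(\sigma)\leq\beta\}$ is the closure of the solitons whose $y_s$ vanish outside a subset of degree $\beta$, by~\ref{comp}(3). The bracket of $y_s$ with any $w_{s'}$ or $y_{s'}$ is divisible by $y_s$, so this subset is a Poisson subvariety.

Given $m\in\Att\cap\Sigma$, construct $Y_0\supset Y_1\supset\cdots$ as in the proof of~\ref{pure}, starting from $Y_0=\Sigma$. By the previous paragraph and induction, the Hamiltonian vector fields of $\cA^+$ are tangent to every $Y_k$. We claim that $\dim Y_k=\frac12\dim\Sigma+r$, with $r\geq0$ and $\omega^{r+1}|_{Y_k}=0$. This is clear for $k=0$.

Assume the claim for $Y_k$, and let $\phi\in\cA^+$ be the function used to define $Y_{k+1}$. Contracting $\omega^{r+1}$ with the Hamiltonian field of $\phi$ gives $d\phi\wedge\omega^r=0$ on $Y_k$. As $\phi$ is not constant on $Y_k$, we get $r\geq1$. On the normalization of $Y_k$, near a general point of a divisor over $Y_{k+1}$, the function $\phi$ is a power of a local analytic coordinate $g$. Then $dg\wedge\omega^r=0$, so $\omega^r|_{Y_{k+1}}=0$. This proves the claim. The last $Y_k$ is a subvariety of $\Att\cap\Sigma$ through $m$ of dimension at least $\frac12\dim\Sigma$.
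\end{proof}

\subsection{Hyperbolic restriction}

Let $\IC$ be the intersection complex of $\cM$, normalized to be perverse, and let $\jmath:\Att\to\cM$ be the inclusion. Since there is at most one fixed point, the hyperbolic restriction of $\IC$ is the graded vector space $\Phi(\IC)=H^*(\Att,\jmath^!\IC)$.

\begin{theorem}\label{hyper}
The space $\Phi(\IC)$ is concentrated in degree $0$, where it is canonically isomorphic to $H^{\mathrm{BM}}_{2n}(\Att)$.
\end{theorem}

\begin{proof}
Hamiltonian flows show that the stalks of $\IC$ have constant dimensions along each leaf. On a leaf $\Sigma$ other than the open one, they thus lie in degrees less than $-\dim\Sigma$. By~\ref{lagr}, $H_c^k(\Att\cap\Sigma,\IC)=0$ for $k\geq0$. Let $\Att^\circ$ be the part of $\Att$ in the open leaf. We get $H_c^k(\Att,\IC)=0$ for $k>0$, and an exact sequence
\[
H_c^{-1}(\Att\setminus\Att^\circ,\IC)\to H_c^{2n}(\Att^\circ)\to H_c^0(\Att,\IC)\to0 .
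\]
The complex $\IC$ is pure of weight $2n$, so the first term has weights at most $2n-1$. The second term is pure of weight $2n$. Hence the first map is zero. As $\dim(\Att\setminus\Att^\circ)<n$, we obtain $H_c^0(\Att,\IC)=H_c^{2n}(\Att)$.

By Verdier duality, $\Phi(\IC)$ vanishes in negative degrees and equals $H^{\mathrm{BM}}_{2n}(\Att)$ in degree $0$. By Braden's theorem~\cite{Bra}, it is also isomorphic to $H_c^*(\mathfrak R,\IC)$. This vanishes in positive degrees, by the same argument applied to $\mathfrak R$.
\end{proof}

The theorem of the introduction is now proved. Part (1) follows from~\ref{attr}, \ref{pure}, \ref{satake} and~\ref{lagr}. Part (2) is~\ref{hyper}, part (3) follows from~\ref{stable} and~\ref{satake}, and part (4) is~\ref{crystal}.

\end{document}
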